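# The maximum number of edges in a k-critical graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_k(n)$ be the maximum number of edges in a $k$-critical graph on $n$ vertices. In 1949 Erdős asked for the value of $\lim f_k(n)/n^2$. We answer this for every $k\ge12$, and also find the order of the second term:
$$f_k(n)=\Big(1-\frac1{k-4}\Big)\frac{n^2}2-\Theta_k(n^{3/2}).$$
We also improve Toft's 1970 lower bounds for $k=5$ and all $k\ge7$, and the best known upper bound for all $k\ge8$.

## 1. Introduction

A graph is *$k$-critical* if it has chromatic number $k$ and all its proper subgraphs are $(k-1)$-colourable. Erdős asked in 1949 for the maximum number $f_k(n)$ of edges in such a graph on $n$ vertices, and in particular for $\lim f_k(n)/n^2$ (see [4, 8]).

### Previous results

Dirac [5] observed that the join of two odd cycles of equal length is 6-critical and has $n^2/4+n$ edges. Toft [13] constructed $k$-critical graphs with $(c_k-o(1))n^2$ edges, where
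$$c_4=\frac1{16},\qquad c_5=\frac4{31},\qquad c_k=\frac12-\frac3{2k-\delta_k}\quad(k\ge6),$$
and $\delta_k=0,\ 8/7,\ 44/23$ for $k\equiv0,1,2\pmod 3$, respectively. Erdős suggested that $f_k(n)\sim\frac12(1-1/\lfloor k/3\rfloor)n^2$ for $k\ge6$ [2]. This agrees with Toft's constant exactly when $3\mid k$.

Stiebitz [12] proved that $f_k(n)<(1-\frac1{k-2})\frac{n^2}2$ for large $n$. Luo, Ma and Yang [10] lowered this bound by $n^2/(36(k-1)^2)$, and proved that $f_4(n)<0.164n^2$ for large $n$. They record that Toft's constants had never been improved, and that the limit was not known to exist for any $k\ge4$.

I also recall a 2026 announcement of 12-critical graphs with $(2/5+o(1))n^2$ edges, for which I cannot supply a reference. The constant obtained below for $k=12$ is $7/16>2/5$.

### New results

Throughout, $k$ is fixed and implicit constants may depend on it.

**Theorem 1.** For every $k\ge12$ there are $c,C>0$ such that, for all large $n$,
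$$\Big(1-\frac1{k-4}\Big)\frac{n^2}2-Cn^{3/2}\ \le\ f_k(n)\ \le\ \Big(1-\frac1{k-4}\Big)\frac{n^2}2-cn^{3/2}.$$
In particular, $\lim f_k(n)/n^2=\dfrac{k-5}{2(k-4)}$.

**Theorem 2.**

- (a) The lower bound in Theorem 1 holds for every $k\ge6$.
- (b) $f_5(n)\ge\frac4{27}n^2-O(n^{3/2})$.
- (c) For $8\le k\le11$, we have $\limsup f_k(n)/n^2<\frac12\big(1-\frac1{k-3}\big)$.

| $k$ | 5 | 7 | 8 | 9 | 12 |
|---|---|---|---|---|---|
| Toft's constant | 4/31 | 4/15 | 31/108 | 1/3 | 3/8 |
| New constant | 4/27 | 1/3 | 3/8 | 2/5 | 7/16 (optimal) |

Thus the formula suggested by Erdős fails for every $k\ge7$. We do not determine the limit for $4\le k\le11$. In particular, we do not decide whether $f_6(n)\sim n^2/4$.

### Method and credit

The constructions use the idea with which Dvořák and Feghali [6] solved Grünbaum's problem on 4-critical planar graphs. One starts with a dense colourable graph and attaches gadgets on only $O(\sqrt n)$ vertices. The gadgets destroy colourability, but deleting almost any edge of the dense part restores it. Any critical subgraph then keeps all those edges, so the gadgets need not themselves be critical.

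We control the dense part through the rows and columns of a grid, as Pegden [11] does for triangle-free critical graphs. The gain comes from a gadget that activates only two parts of a multipartite graph at a time. All parts can then share the same three spare colours.

The upper bound combines a lemma of Luo, Ma and Yang with a new dimension bound (Lemma 5). Linear algebra was used for critical hypergraphs by Lovász [9]. Our greedy choice of a clique is a weighted form of the procedure of Faudree used in [3].

**Notation.** For a set $S$, let $N(S)$ be its set of *common* neighbours. Let $\overline N(v)=V(G)\setminus N(v)$. Its elements, which include $v$, are the *non-neighbours* of $v$. We write $x_+=\max(x,0)$.

## 2. Constructions

Let $q=k-1\ge4$. Each graph we build contains a *palette*, that is, a copy of $K_q$ whose vertices name the $q$ colours. We restrict a vertex to a *list* of colours by joining it to the palette vertices outside that list.

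The next lemma is a form of the standard reduction from satisfiability to colouring [7].

**Lemma 3.** Let $C$ be a set of vertices and $\mathcal R$ a set of $q$-colourings of $C$. Suppose that membership of $\psi$ in $\mathcal R$ is decided by a Boolean circuit with $g$ gates of fan-in at most two, whose inputs are the statements "$\psi(v)=j$". Then there is a graph on $O(g+|C|)$ vertices, containing $C$ and the palette, such that a colouring of $C$ extends to it if and only if the colouring belongs to $\mathcal R$.

*Proof.* Given vertices $u,w$ and distinct colours $c,c'$, choose a third colour $e$. Add a path $uyy'w$, where $y$ has list $\{c,e\}$ and $y'$ has list $\{e,c'\}$. A colouring of $(u,w)$ extends to this path unless it is $(c,c')$.

We can now forbid any single pattern $(c_1,\dots,c_r)$ on vertices $(u_1,\dots,u_r)$, where $r\le3$. As $q\ge4$, there are distinct colours $c'_1,\dots,c'_r$ with $c_i'\ne c_i$. Add a vertex $w$ with list $\{c'_1,\dots,c'_r\}$, and forbid $(c_i,c_i')$ on $(u_i,w)$ for each $i$.

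Hence any relation on at most three vertices can be imposed using $O(1)$ new vertices. Represent each input and each gate by a vertex with a two-element list. Impose the relations defining their values, and require the output to be true. ∎

We use two classical facts (see [8]). First, the Hajós join of two $k$-critical graphs, with $n_i$ vertices and $e_i$ edges, is $k$-critical and has $n_1+n_2-1$ vertices and $e_1+e_2-1$ edges. Second, for $k\ge4$ there are $k$-critical graphs of every order at least $k+2$. These give the following principle.

> **(∗)** Suppose that $G$ has at most $n-k-1$ vertices and is not $q$-colourable, and that $G-e$ is $q$-colourable for every $e\in E_0\subseteq E(G)$. Then $f_k(n)\ge|E_0|$.

Indeed, a minimal non-$q$-colourable subgraph of $G$ is $k$-critical and contains $E_0$. One Hajós join brings its order to exactly $n$.

### Proof of Theorem 2(a)

Let $m=k-4\ge2$, and call the colours $1,\dots,m,\alpha,\beta,\gamma$. Take a complete $m$-partite graph with parts $V_1,\dots,V_m$, each arranged as an $h\times h$ array. Let $E_0$ be its edge set. Give the vertices of $V_i$ the list $\{i,\alpha,\beta,\gamma\}$.

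For each row add one *control* vertex, adjacent to that row. For each column add two controls, adjacent to that column. For each $i$, fix an *idle* colour in $\{1,\dots,m\}\setminus\{i\}$ for the controls of $V_i$.

For an edge $ab$ with $a\in V_i$ and $b\in V_j$, define a colouring $\psi_{ab}$ of the controls as follows.

- The control of the row of $a$ has colour $i$, and that of the row of $b$ has colour $j$.
- The two controls of the column of $a$ have colours $\alpha,\beta$, in that order. The same holds for the column of $b$.
- All other controls are idle.

The set $\mathcal R=\{\psi_{ab}:ab\in E_0\}$ is recognised by a circuit of size $O(h)$. The circuit checks that every row and column is either idle or active in the prescribed way. It then checks that two parts have exactly one active row and one active column each, and that the other parts have none. Attach the graph from Lemma 3, and call the result $G$. It has $mh^2+O(h)$ vertices.

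In a $q$-colouring of $G$, the controls would be coloured by some $\psi_{ab}$. Both $a$ and $b$ would then be forced to have colour $\gamma$. So $G$ is not $q$-colourable.

To colour $G-ab$, use $\psi_{ab}$ and extend it to the graph from Lemma 3. Colour $a$ and $b$ with $\gamma$, the rest of the row of $a$ with $\alpha$, and the rest of the row of $b$ with $\beta$. Give every remaining vertex of each $V_\ell$ colour $\ell$. This colouring is proper.

Now apply (∗) with $h=\sqrt{n/m}-O(1)$. It gives
$$f_k(n)\ge\binom m2h^4=\Big(1-\frac1m\Big)\frac{n^2}2-O(n^{3/2}).\qquad∎$$

### Proof of Theorem 2(b)

Use the colours $0,1,2,3$. Take three $h\times h$ arrays $P_1,P_2,P_3$ of vertices. For $x\in P_\ell$ and $i\in\{1,2,3\}\setminus\{\ell\}$, add a vertex $x^i$ adjacent to $x$, with list $\{0,i\}$. Let $V_i$ consist of the $2h^2$ vertices with superscript $i$. Add all edges between different sets $V_i$.

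Give every row of each array two controls, and every column one control. The idle colour for $P_\ell$ is a fixed colour outside $\{0,\ell\}$.

Call an edge $x^iy^j$, with $i<j$, *good* if $x$ and $y$ lie in no common row or column. There are $12h^4-O(h^3)$ good edges. For such an edge, let $x\in P_\ell$ and $y\in P_r$, and define $i',j'$ by $\{i,i',\ell\}=\{j,j',r\}=\{1,2,3\}$. Colour the controls as follows.

- The row of $x$ gets $(\ell,i')$, and the column of $x$ gets $0$.
- The row of $y$ gets $(0,j')$, and the column of $y$ gets $r$.
- All other controls are idle.

These colourings are again recognised by a circuit of size $O(h)$. There are boundedly many choices of $(i,j,\ell,r)$, and for each we check that every prescribed pattern occurs once and that all other rows and columns are idle. Lemma 3 gives a graph on $9h^2+O(h)$ vertices.

The control colouring above forces $x$ to have colour $i$ and $y$ to have colour $j$. Both $x^i$ and $y^j$ must then have colour $0$. So the graph is not 4-colourable.

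After deleting $x^iy^j$, keep these forced colours. Give colour $0$ to the other vertices in the row of $x$ and in the column of $y$. For each $s$, give colour $s$ to all remaining vertices of $P_s\cup V_s$. This colouring is proper. Since $12/9^2=4/27$, the result follows from (∗). ∎

## 3. Cliques in critical graphs

From now on, $G$ is $k$-critical with $k\ge8$, and $V=V(G)$. We use the following fact repeatedly. In a $(k-1)$-colouring of $G-ab$, the ends of the deleted edge $ab$ have the same colour, and each has a neighbour of every other colour. Otherwise we could colour $G$.

Part (ii) of the next lemma is essentially [10, Lemma 2.1].

**Lemma 4.**

- (i) If $Q$ is a clique of size $k-2$, then two distinct vertices of $N(Q)$ have no common neighbour outside $Q$.
- (ii) Let $Q$ be a clique of size $k-3$, let $u\notin Q$, and let $v\in W\subseteq N(Q\cup\{u\})$. If $A\supseteq W$ is independent, then $|\overline N(v)|\ge|A|+|W|-1$. In all cases, $|\overline N(v)|\ge2|W|-3$.

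*Proof.* (i) Suppose that $x,y\in N(Q)$ have a common neighbour $u\notin Q$. In a $(k-1)$-colouring of $G-ux$, both $x$ and $y$ have the one colour missing from $Q$. So does $u$, which is impossible because $uy$ is an edge.

(ii) For $w\in W$, colour $G-uw$ with $k-1$ colours. Two colours are missing from $Q$. The vertices $u,w$ have one of them, so all of $W\setminus\{w\}$ has the other. Let $w'$ be a neighbour of $w$ with this second colour. Then $N(w')\cap W=\{w\}$.

The vertices $w'$ are distinct and lie outside every independent set $A\supseteq W$. All but one of them are non-neighbours of $v$. This proves the first inequality.

We also saw that $W\setminus\{w\}$ is independent for every $w\in W$. If $|W|\ge3$, then $W$ is therefore independent, and we may take $A=W$. If $|W|\le2$, the second inequality is trivial. ∎

**Lemma 5.** Let $K$ be a clique of size $k-3$, and let $v_1,v_2\in K$ be distinct. For $i=1,2$, let $A_i\subseteq N(K\setminus\{v_i\})$ be an independent set containing $v_i$. Then the number of non-adjacent pairs in $A_1\times A_2$ is at least
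$$\prod_{i=1}^2\big(2|A_i|-|\overline N(v_i)|-1\big)_+ .$$

*Proof.* The sets $A_1\subseteq\overline N(v_1)$ and $A_2\subseteq N(v_1)$ are disjoint. Put $B_i=A_i\setminus\{v_i\}$ and $X_i=\overline N(v_i)\setminus A_i$. Let $L_i\subseteq\mathbb R^{B_i}$ be spanned by the indicator functions of the sets $N(x)\cap B_i$, for $x\in X_i$. Its codimension $r_i$ satisfies
$$r_i\ge(|B_i|-|X_i|)_+=\big(2|A_i|-|\overline N(v_i)|-1\big)_+ .$$
The subspace
$$L=L_1\otimes\mathbb R^{B_2}+\mathbb R^{B_1}\otimes L_2$$
of $\mathbb R^{B_1\times B_2}$ has codimension $r_1r_2$. Let $E\subseteq B_1\times B_2$ be the set of adjacent pairs. We show that the restriction map $L\to\mathbb R^E$ is onto. This gives $|E|\le|B_1||B_2|-r_1r_2$, which proves the lemma.

Fix $(a,b)\in E$ and a $(k-1)$-colouring of $G-ab$. Let $v_1,v_2$ have colours $1,2$, and let $3,4$ be the colours missing from $K$. Every vertex of $B_i$ has colour $i$, $3$ or $4$. So we may assume that $a$ and $b$ have colour $3$.

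Let $x_1$ be a neighbour of $a$ with colour $1$, and let $x_2$ be a neighbour of $b$ with colour $2$. Then $x_i\in\overline N(v_i)$. Also $x_i\notin A_i$, because $A_i$ is independent. Thus $x_i\in X_i$.

Let $\sigma$ be $1$ on vertices of colour $3$, $-1$ on vertices of colour $4$, and $0$ elsewhere. The function
$$F(u,v)=\tfrac12\,\mathbf 1_{N(x_1)}(u)\,\mathbf 1_{N(x_2)}(v)\,\big(\sigma(u)+\sigma(v)\big)$$
belongs to $L$, and $F(a,b)=1$. Consider any other $(u,v)\in E$. If $u\in N(x_1)$ and $v\in N(x_2)$, then $u$ and $v$ have different colours from $\{3,4\}$, so $F(u,v)=0$. Otherwise $F(u,v)=0$ trivially. Hence $F$ restricts to the indicator of $(a,b)$ on $E$. ∎

## 4. The leading term

Put $m=k-4$. Let $M=m$ if $m\ge8$, and let $M=m+1$ if $4\le m\le7$.

We consider sequences of $k$-critical graphs whose order $n$ tends to infinity. We write $x\lesssim y$ for $x\le y+o(1)$. Set
$$\lambda=n/M,\qquad \|S\|=|S|/\lambda,\qquad t(v)=\|\overline N(v)\| .$$
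Thus $\|V\|=M$.

**Proposition 6.** Suppose that $e(G)\ge(1-\frac1M)\frac{n^2}2-o(n^2)$. Then $M=m$. Moreover, for each fixed $\eta>0$, only $o(n)$ vertices satisfy $t(v)>1+\eta$.

For $8\le k\le11$ this says that no such sequence exists, which is Theorem 2(c).

### Preliminaries

Call $U\subseteq V$ *dense* if $\|\overline N(v)\cap U\|\le7/6$ for all $v\in U$. If also $\|U\|\ge12/5$, then any two vertices of $U$ have at least $\lambda/15$ common neighbours. For large $n$, Lemma 4(i) therefore gives the following.

> **(F)** If $U$ is dense and $\|U\|\ge12/5$, then a clique of size at least $m+2$ has at most one common neighbour in $U$.

For a clique $K=\{v_1,\dots,v_s\}\subseteq U$, define
$$A_i=\{v\in U:\overline N(v)\cap K=\{v_i\}\},\quad a_i=\|A_i\|,\quad \nu_i=(2a_i-t(v_i))_+ .\tag{1}$$
The sets $A_i$ are disjoint, and $v_i\in A_i$. A vertex of $U$ outside $N(K)\cup\bigcup_i A_i$ has at least two non-neighbours in $K$. Consequently, if $|N(K)\cap U|\le1$, then
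$$2\|U\|\lesssim\sum_{i=1}^s\big(\|\overline N(v_i)\cap U\|+a_i\big).\tag{2}$$

**Lemma 7.** There is $\delta=\delta(k)>0$ with the following property. Let $U$ be dense with $\|U\|\ge(m+2)/2$. Let $K\subseteq U$ be a clique of size $s\in\{m+1,m+2\}$ for which every $A_i$ is independent. Then
$$\frac{7s}9+\frac14\sum_i\nu_i\lesssim M-\delta .$$

*Proof.* Since $A_i$ is independent and $U$ is dense, the number of non-adjacent pairs in $A_i\times(U\setminus A_i)$ is at most
$$a_i\big(\tfrac76-a_i\big)\lambda^2\le\tfrac{49}{144}\lambda^2.\tag{3}$$

Suppose first that $s=m+2$. For $u\in(U\cap N(v_i))\setminus K$, apply Lemma 4(ii) with $Q=K\setminus\{v_i\}$, $W=A_i\cap N(u)$, $A=A_i$ and $v=v_i$. It gives $a_i+\|W\|\lesssim t(v_i)$, and so $\nu_i\lesssim\|A_i\setminus N(u)\|$. There are at least $(\|U\|-7/6)\lambda-s$ such vertices $u$, all outside $A_i$. By (3),
$$\nu_i\lesssim\frac{49}{144(\|U\|-7/6)}.$$

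If $m\ge8$, then $\|U\|\ge5$, and the conclusion follows from
$$(m+2)\big(\tfrac79+\tfrac{49}{2208}\big)<\tfrac45(m+2)\le m.$$
If $4\le m\le7$, then $\|U\|\ge3$, and it follows from
$$(m+2)\big(\tfrac79+\tfrac{49}{1056}\big)<\tfrac56(m+2)\le m+1 .$$

Now suppose that $s=m+1\ge5$, and let $S=\sum_i\nu_i$. We have $\nu_i\le a_i\le7/6$. By Lemma 5, for $i\ne j$ there are at least $(\nu_i\nu_j-o(1))\lambda^2$ non-adjacent pairs in $A_i\times A_j$. Thus (3) gives
$$S\big(S-\tfrac76\big)\le\sum_i\nu_i(S-\nu_i)\lesssim\tfrac{49}{144}s .$$
If $S\ge3s/7$, then the left side is at least $\frac{3s}7(\frac{15}7-\frac76)=\frac{41}{98}s$, which is too large. Hence $S<3s/7$ for large $n$, and
$$\tfrac{7s}9+\tfrac S4\le\tfrac{223}{252}(m+1)<\tfrac89(m+1)\le M.\qquad∎$$

We also need an elementary inequality.

**Lemma 8.** Let $0\le w\le p\le d\le7/6$ and $z\ge0$. Put $c=d+\frac27z$ and $g=p(1-c)+\frac d2$. Then
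$$g\le\tfrac7{12}\qquad\text{and}\qquad g+\tfrac w2\le\tfrac79+\tfrac14(2w-d-z)_+ .$$

*Proof.* If $c\ge1$, then $g\le d/2\le7/12$. Otherwise $g\le d(\frac32-d)\le\frac9{16}<\frac7{12}$.

For the second inequality, we may replace $w$ by $\min(w,(d+z)/2)$, and so assume that $2w\le d+z$. Then $c\ge(5d+4w)/7$. As $g$ is affine in $p$, it suffices to treat $p=w$ and $p=d$.

If $p=w$, then
$$g+\tfrac w2\le w\big(\tfrac32-\tfrac{5d+4w}7\big)+\tfrac d2 .$$
This bound is affine in $d\in[w,7/6]$. Its values at the endpoints are $w(2-\frac97w)$ and $w(\frac23-\frac47w)+\frac7{12}$. Both quadratics have maximum $7/9$.

If $p=d$, then $g+\frac w2=d(\frac32-c)+\frac w2$. For $w\le d/2$, this is at most $d(\frac74-d)\le\frac{49}{64}<\frac79$. For $d/2\le w\le d$, the inequality $c\ge(5d+4w)/7$ gives a bound affine in $w$. Its values at the endpoints are $d(\frac74-d)$ and $d(2-\frac97d)$, both at most $7/9$. ∎

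### Proof of Proposition 6

Define
$$\Phi=\frac1\lambda\sum_{v\in V}(2-t(v))=2M-\frac{n^2-2e(G)}{\lambda^2}.$$
The hypothesis says that $M\lesssim\Phi$. Our choice of $M$ ensures that
$$\max\Big\{\frac{24}5,\ \frac{3(m+2)}4,\ \frac{7m+28}{12},\ \frac{7m}9+\frac74\Big\}<M.\tag{4}$$

**Step 1: a dense set.** Choose $U\subseteq V$ to maximise $(\frac76\lambda-1)|U|-e(\overline G[U])$, where $\overline G$ is the complement of $G$. Put
$$d(v)=\|\overline N(v)\cap U\|,\qquad z(v)=\|\overline N(v)\setminus U\|,\qquad c(v)=d(v)+\tfrac27z(v).$$
Comparing $U$ with $U\setminus\{v\}$ shows that $U$ is dense. Comparing it with $U\cup\{v\}$ shows that $d(v)\ge\frac76-\frac1\lambda$ for $v\notin U$.

For $v\notin U$ we therefore have, uniformly, $2-t(v)\le2-d(v)\lesssim\frac57d(v)$. Double counting gives $\sum_{v\notin U}d(v)=\sum_{v\in U}z(v)$. Since $t=d+z$, it follows that
$$\Phi\lesssim\frac1\lambda\sum_{v\in U}(2-c(v)).\tag{5}$$
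In particular $M\lesssim2\|U\|$. By (4), $\|U\|\ge12/5$ for large $n$, so (F) applies.

**Step 2: a greedy clique.** Let $R_1=U$. While $R_i\neq\emptyset$ and $i\le m+2$, choose $v_i\in R_i$ with $c(v_i)$ minimum, and set
$$P_i=R_i\cap\overline N(v_i),\qquad R_{i+1}=R_i\cap N(v_i).$$
This produces a clique $K=\{v_1,\dots,v_s\}$ with $s\le m+2$. By (F), $|N(K)\cap U|\le1$. So the disjoint sets $P_i$ cover all but at most one vertex of $U$.

Write $p_i=\|P_i\|$, $d_i=d(v_i)$ and $c_i=c(v_i)$, and use the notation (1). Then $A_i\subseteq P_i$ and $a_i\le p_i\le d_i\le c_i$. By (5) and the choice of $v_i$,
$$\Phi\lesssim\sum_{i=1}^sp_i(2-c_i).\tag{6}$$
Since $c_i\ge p_i$, the Cauchy–Schwarz inequality gives $\Phi\lesssim2\|U\|-\|U\|^2/(m+2)$. If $\|U\|<(m+2)/2$, the right side is at most $3(m+2)/4$, contrary to (4). So $\|U\|\ge(m+2)/2$.

Put $g_i=p_i(1-c_i)+d_i/2$. By (2), we have $\sum p_i\lesssim\frac12\sum(d_i+a_i)$. Thus (6) gives
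$$\Phi\lesssim\sum_{i=1}^s\Big(g_i+\frac{a_i}2\Big).\tag{7}$$

**Step 3: $s\le m$ for large $n$.** Suppose that $s\in\{m+1,m+2\}$. If all the sets $A_i$ are independent, then (7) and Lemmas 8 and 7 give
$$\Phi\lesssim\frac{7s}9+\frac14\sum_i\nu_i\lesssim M-\delta,$$
a contradiction.

So some $A_\ell$ contains an edge $xy$. Neither end is $v_\ell$, since $v_\ell$ has no neighbour in $A_\ell$. The set $K'=(K\setminus\{v_\ell\})\cup\{x,y\}$ is a clique of size $s+1\ge m+2$.

For each $j$, let $W_j=A_j\cap N(x)\cap N(y)$ and $w_j=\|W_j\|$. Since $W_\ell\subseteq N(K')$, (F) gives $|W_\ell|\le1$. Since $U$ is dense, $\sum a_j\le\sum w_j+7/3$. Hence (7) yields
$$\Phi\lesssim\frac76+g_\ell+\sum_{j\ne\ell}\Big(g_j+\frac{w_j}2\Big).\tag{8}$$
For $j\ne\ell$, we have $v_j\in W_j\subseteq N(K'\setminus\{v_j\})\cap N(v_\ell)$.

- If $s=m+2$, then (F) gives $|W_j|\le1$. By (8) and Lemma 8,
$$\Phi\lesssim\tfrac76+\tfrac7{12}(m+2)=\tfrac{7m+28}{12}.$$
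- If $s=m+1$, apply Lemma 4(ii) with $Q=K'\setminus\{v_j\}$ and $u=v_\ell$. It gives $2w_j\lesssim t(v_j)$ for $j\neq\ell$. By (8) and Lemma 8,
$$\Phi\lesssim\tfrac76+\tfrac7{12}+\tfrac{7m}9=\tfrac{7m}9+\tfrac74.$$

Both conclusions contradict (4).

**Step 4: near equality.** We have
$$p_i(2-c_i)=1-(1-p_i)^2-p_i(c_i-p_i)\le1 .$$
Since $M\lesssim\Phi$ and $s\le m\le M$, inequality (6) forces $s=m=M$. It also forces $p_i\to1$ and $c_i\to1$ for every $i$.

Thus $|U|=n-o(n)$, and every $v\in U$ satisfies $t(v)\ge c(v)\ge c_1=1-o(1)$. On the other hand, the average of $t$ over $V$ is $2-\Phi/M\le1+o(1)$. So for fixed $\eta>0$, only $o(n)$ vertices have $t(v)>1+\eta$. ∎

## 5. Proof of Theorem 1

The lower bound is Theorem 2(a). For the upper bound, let $m=M=k-4\ge8$ and $\rho=1-1/m$. If the bound fails for every $c>0$, then there is a sequence of $k$-critical graphs with $n\to\infty$ and
$$e(G)\ge\rho\,\frac{n^2}2-o(n^{3/2}).\tag{9}$$
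Let $\eta=1/(4m)$, and now put $U=\{v:t(v)\le1+\eta\}$. This set is dense. By Proposition 6, $|U|=n-o(n)$.

**Step 1: $G[U]$ has no clique of size $m+1$.** Let $K=\{v_1,\dots,v_s\}$ be a maximum clique of $G[U]$, and suppose that $s\ge m+1$. Since $G$ is $k$-critical and $n>k$, we have $s\le m+3$.

As $K$ is maximum, it has no common neighbour in $U$, and the sets $A_i$ in (1) are independent. By (2),
$$2m\lesssim\sum_i(t(v_i)+a_i).$$
If $s=m+3$, then (F) gives $|A_i|=1$ for all $i$. Thus $2m\lesssim(m+3)(1+\eta)$, which is false. Otherwise we use $a_i\le(t(v_i)+\nu_i)/2$ and $\eta\le1/32$ to obtain
$$m\lesssim\tfrac34(1+\eta)s+\tfrac14\sum_i\nu_i\le\tfrac{7s}9+\tfrac14\sum_i\nu_i .$$
This contradicts Lemma 7.

**Step 2: $G$ is close to a complete $m$-partite graph.** The Andrásfai–Erdős–Sós theorem [1] states that a $K_{m+1}$-free graph on $n'$ vertices with minimum degree greater than $(1-\frac3{3m-1})n'$ is $m$-colourable. It applies to $G[U]$ for large $n$, because $(1+\eta)/m<3/(3m-1)$.

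Let $V_1,\dots,V_m$ be the resulting colour classes. Each has at most $(1+\eta)n/m$ vertices, by the definition of $U$. Hence each has at least $3n/(4m)$ vertices for large $n$.

Let $r=n-|U|=o(n)$, and let $D$ be the number of non-adjacent pairs of vertices in different classes. Every vertex outside $U$ has degree less than $(\rho-\eta/m)n$. Therefore
$$e(G)\le\rho\frac{(n-r)^2}2-D+r\Big(\rho-\frac\eta m\Big)n=\rho\frac{n^2}2-D-r\Big(\frac{\eta n}m-\frac{\rho r}2\Big).$$
By (9), $D=o(n^{3/2})$ and $r=o(\sqrt n)$.

It follows that all but $o(n)$ vertices of $U$ have $o(\sqrt n)$ non-neighbours in the other classes. From these vertices, greedily choose a new clique $K=\{v_1,\dots,v_m\}$ with $v_i\in V_i$. Put
$$B_i=V_i\cap N(K\setminus\{v_i\}),\qquad Z=V\setminus(B_1\cup\dots\cup B_m).$$
Then $|Z|=o(\sqrt n)$. The number of non-adjacent pairs in $(V\setminus B_1)\times B_1$ is at most
$$D+n|Z|=o(n^{3/2}).\tag{10}$$
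We will find more such pairs than this.

**Step 3: cleaning two classes.** Let $A$ consist of the vertices of $B_1\setminus\{v_1\}$ with at most $\sqrt n$ non-neighbours in $B_2$. Define $B\subseteq B_2\setminus\{v_2\}$ symmetrically. This discards $o(n)$ vertices.

While some $x\in Z$ has between $1$ and $4\sqrt n$ neighbours in $A$, delete these neighbours from $A$. Do the same for $B$. Each $x$ is used at most once on each side, so at most $8\sqrt n\,|Z|=o(n)$ further vertices are deleted.

Now every vertex of $Z$ has either no neighbours or more than $4\sqrt n$ neighbours in $A$, and likewise in $B$. Fix $b\in B$ and let $W=N(b)\cap A$. For large $n$, we have $|W|\ge n/(2m)$.

**Step 4: the colourings of $G-ab$.** Let $a\in W$. Take a $(k-1)$-colouring of $G-ab$ in which $v_i$ has colour $i$ for each $i$. Call the other three colours *spare*. Each vertex of $B_i$ has colour $i$ or a spare colour. So $a$ and $b$ share a spare colour $\gamma$.

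Choose a neighbour $x(a)$ of $a$ with colour $1$. It is not in $B_1$, which is independent. It is not in any other $B_i$, since those sets lie in $N(v_1)$. Hence $x(a)\in Z$.

The vertex $x(a)$ therefore has more than $4\sqrt n$ neighbours in $A$, and all of them have spare colours. So some spare colour $\alpha$ appears on more than $\sqrt n+1$ vertices of $A$. In $G-ab$, each vertex of $B$ has at most $\sqrt n+1$ non-neighbours in $A$. Thus $\alpha$ does not appear on $B$.

Symmetrically, some spare colour $\beta$ appears on $B$ but not on $A$. As $\gamma$ appears on both, the three spare colours are exactly $\alpha,\beta,\gamma$.

Consider a vertex of $N(x(a))\cap W$ other than $a$. It has a spare colour. That colour is not $\beta$, since the vertex lies in $A$, and it is not $\gamma$, since the vertex is adjacent to $b$. So it is $\alpha$. Choose a neighbour $y(a)$ of $a$ with colour $\alpha$. Then $y(a)\notin B_1$, and
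$$N(x(a))\cap N(y(a))\cap W=\{a\}.\tag{11}$$

**Step 5: counting.** Let $(a,a')$ be an ordered pair of distinct vertices of $W$ with $x(a)=x(a')$. By (11), $(y(a),a')$ is a non-adjacent pair in $(V\setminus B_1)\times B_1$. This pair determines $(a,a')$: the vertex $a'$ determines $x(a)=x(a')$, and then (11) determines $a$.

By the Cauchy–Schwarz inequality, the number of such pairs $(a,a')$ is at least
$$\frac{|W|^2}{|Z|}-|W|.$$
Since $|W|\ge n/(2m)$ and $|Z|=o(\sqrt n)$, this exceeds $n^{3/2}$ for large $n$. This contradicts (10) and proves Theorem 1. ∎
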